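\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{thm}
\newcommand\para{\par\medskip\refstepcounter{thm}\textbf{\thethm.}\ }
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\newcommand\C{\mathbf C}
\newcommand\R{\mathbf R}
\newcommand\fp{\mathfrak p}
\newcommand\fg{\mathfrak g}
\newcommand\fc{\mathfrak c}
\newcommand\fa{\mathfrak a}
\newcommand\Four{\mathfrak F}
\newcommand\SA{\mathscr A}
\newcommand\SB{\mathscr B}
\newcommand\SE{\mathscr E}
\newcommand\SF{\mathscr F}
\newcommand\SG{\mathscr G}
\newcommand\SH{\mathscr H}
\newcommand\SL{\mathscr L}
\newcommand\SN{\mathscr N}
\newcommand\SO{\mathscr O}
\newcommand\SP{\mathscr P}
\newcommand\SSp{\mathscr S}
\newcommand\SV{\mathscr V}
\newcommand\IC{\operatorname{IC}}
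\newcommand\Ind{\operatorname{Ind}}
\newcommand\tr{\operatorname{tr}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\ad{\operatorname{ad}}
\newcommand\reg{^{\mathrm{reg}}}
\newcommand\rs{^{\mathrm{rs}}}
\newcommand\la{\lambda}
\newcommand\ka{\kappa}
\newcommand\ga{\gamma}
\newcommand\ve{\varepsilon}
\newcommand\al{\alpha}
\newcommand\be{\beta}

\begin{document}
\title[Fourier transforms and stalks for $GL_N/O_N$]
{Fourier transforms and stalks in the generalized Springer correspondence for $GL_N/O_N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To each simple $O_N$-equivariant perverse sheaf on the variety of nilpotent symmetric matrices we attach, by an elementary rule, a triple of partitions $(\al,\be,\mu)$ with $\al,\be$ $2$-restricted. We show that this triple labels its Fourier transform. We also express its characteristic cycle, and the characters of the component groups on its stalks, through characters of the quantum general linear group at a fourth root of unity. This extends the generalized Springer correspondence of Shoji and Yang to a description of the cuspidal sheaves themselves, and determines the bijection of Chen, Vilonen and Xue.
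\end{abstract}
\maketitle

\section*{Introduction}

For $GL_N$, the intersection cohomology complex of the nilpotent orbit of type $\la$ is governed by the Schur function $s_\la$. Its Fourier transform comes from the irreducible representation of $S_N$ labelled by the transpose $\la^t$ ([HK]). Its stalks are given by the expansion of $s_\la$ in Hall--Littlewood functions ([L]), and its characteristic cycle by the expansion in monomial functions ([EM]).

Shoji and Yang [SY] studied the symmetric space $GL_N/O_N$, whose unipotent variety is isomorphic to the variety $\SN$ of nilpotent symmetric matrices. They divided the simple equivariant perverse sheaves on $\SN$ into series, one for each cuspidal pair in size $N-2m$, and parametrized each series explicitly by the irreducible representations of $S_m$. Cuspidal pairs are abundant here: for $SO_7$ they are $16$ of the $32$ pairs. A cuspidal pair is the only member of its series, so the correspondence does not describe its sheaf.

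In this paper we obtain analogues of all three statements above, for every pair, cuspidal or not. Let $\IC(\la,\tau)$ be the simple perverse sheaf given by the orbit $\SO_\la$ and the local system $\tau$. We write $\la=\al+\be+2\mu$, where $\al,\be$ are $2$-restricted and the decomposition is dictated by $\tau$. The partition $\mu$ is the label of [SY]. We prove that the Fourier transform of $\IC(\la,\tau)$ is the complex built from the representation of $S_m$ labelled by $\mu^t$ and the simple modules $D_\al,D_\be$ of Hecke algebras at $q=-1$. The role of $s_\la$ is taken by a product of characters $L_\al,L_\be$ of simple modules for the quantum general linear group with a Frobenius twist of $s_\mu$:
\begin{equation*}\tag{$*$}
L_\al(X)L_\be(X)s_\mu(X^2)=\sum_\ka(-1)^{\dim\SO_\ka}\,\chi(\IC(\la,\tau)_{x_\ka})\,P_\ka(X;-1).
\end{equation*}
Here $x_\ka\in\SO_\ka$ and $P_\ka$ is the Hall--Littlewood function. The monomial coefficients of $(*)$ give the characteristic cycle, and a version of $(*)$ in two sets of variables gives the action of the component groups on the stalks. These results form Theorem \ref{main}. The formula for the stalks holds in every characteristic $\ne2$, which is the generality of [SY].

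The method is to evaluate Fourier transforms at regular elements in two ways. The symmetric matrices are the fixed points of transposition, so the Lefschetz formula reduces one computation to Springer theory for $GL_N$. The other computation takes place on the space of monic polynomials, where the weight spaces of quantum group modules appear. Comparing the two gives $(*)$, and its leading term identifies the orbit.

Over $\C$, Chen, Vilonen and Xue [CVX1] determined the set of all the Fourier transforms, by nearby cycles ([GVX]) and a counting argument. They left open which transform belongs to which pair, and proposed a rule in [CVX1, Conjecture 7.1]. The case of orbits with $x^2=0$ is studied in [CVX2], [CVX3]. Theorem \ref{main}(i) answers the question for all pairs. It is stated and proved independently of that conjecture, and we have not collated the two sets of conventions. Recursive algorithms for the stalks are given in [LY] and [CY]. A link with quantum groups was suggested by Dhillon and Wang (see [MT]), conjectured in categorical form in [CN], and established for $PGL_2(\R)$ by Macerato and Taylor [MT]. Section 2 uses the method of [BFS] and [KS], and the treatment of transposition in Section 4 follows Hotta and Springer's argument for unitary groups [HS]. We do not obtain the grading on the stalks, and we do not treat the other classical symmetric pairs, whose character sheaves are classified in [VX].

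\medskip\noindent{\bf Contents}\\
1. Preliminaries\\
2. Intersection cohomology on the space of polynomials\\
3. Antiorbital complexes\\
4. Trace functions\\
5. Determination of the correspondence\\
6. Positive characteristic\\
Appendix

\section{Preliminaries}

\para\label{orbits}
Until Section 6, varieties and coefficients are complex. Let $V=\C^N$ with the standard symmetric form $(\,,)$. Put $K=O(V)$ and $\fg=\mathfrak{gl}(V)$, and let $x^*$ be the adjoint of $x\in\fg$. Let $\fp=\fp(V)=\{x\mid x^*=x\}$, and let $\SN\subset\fp$ be the set of nilpotent elements. The passage from $K$ to $SO(V)$ is made in \ref{SO}.

We recall some facts from [SY, \S7]. The $K$-orbits $\SO_\la$ in $\SN$ are classified by the Jordan type $\la$, and
\[
d(\la):=\dim\SO_\la=\tbinom{|\la|}2-n(\la),\qquad n(\la)=\sum_{i<j}\min(\la_i,\la_j).
\]
The closure of $\SO_\la$ meets only orbits $\SO_\ka$ with $\ka\le\la$ in the dominance order. For $x\in\SO_\la$, the space $V$ is an orthogonal sum of Jordan blocks $V_i$ of dimension $\la_i$. Let $\ve_i\in K$ be $-1$ on $V_i$ and $1$ on the other blocks. The $\ve_i$ generate the component group $A(x)$ of $Z_K(x)$. Through $\tau_i=\tau(\ve_i)$, the irreducible characters $\tau$ of $A(x)$ are the sequences of signs with $\tau_i=\tau_j$ whenever $\la_i=\la_j$, and $\tau_i=1$ if $\la_i=0$. We write $\IC(\la,\tau)$ for the corresponding simple $K$-equivariant perverse sheaf.

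\para
We use the notation $m_\la,e_\la,h_\la,s_\la,K_{\la\ka}(t)$ and the scalar product $\langle\,,\rangle$ of [M]. We put $e_\ga=\prod e_{\ga_i}$ for any sequence $\ga$ of integers $\ge0$, and $P_\ka=P_\ka(X;-1)$. Thus $P_\ka=m_\ka+{}$lower terms, and $s_\la=\sum_\ka K_{\la\ka}(-1)P_\ka$. We need the identities
\begin{gather}
e_n=\sum_{\ga}(-1)^{n-\ell(\ga)}h_\ga,\label{eh}\\
\langle fg,e_\ka\rangle=\sum_{\ga+\delta=\ka}\langle f,e_\ga\rangle\langle g,e_\delta\rangle,\qquad
\langle f(X^2),e_{2\zeta}\rangle=(-1)^{|\zeta|}\langle f,e_\zeta\rangle.\label{coprod}
\end{gather}
In \eqref{eh}, $\ga$ runs over the compositions of $n$ and $\ell(\ga)$ is the number of parts. If $\ka$ has an odd entry, then $\langle f(X^2),e_\ka\rangle=0$.

\para
Let $B_n$ be the braid group, with generators $\sigma_i$, and let $\sigma_w$ be the positive lift of $w\in S_n$. The algebra $\SH_n=\C B_n/((\sigma_i-1)^2)$ is the Hecke algebra at $q=-1$, with $T_i=-\sigma_i$. For a composition $\ga$ of $n$, with Young subgroup $S_\ga$, put
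\[
z_\ga=\sum_{w\in S_\ga}\sgn(w)\sigma_w .
\]
The $q$-Schur algebra is $\operatorname{End}_{\SH_n}(\bigoplus_\ga z_\ga\SH_n)$. The following facts can be found in [DJ], [D]. Its simple modules $L(\nu)$ are indexed by the partitions of $n$. They have weight spaces $L(\nu)_\ga$, and the character $L_\nu=\sum_\ka\dim L(\nu)_\ka\,m_\ka$ equals $m_\nu+{}$lower terms. The weight space $D_\nu=L(\nu)_{(1^n)}$ is non-zero exactly when $\nu$ is \emph{restricted}, meaning that $\nu_j-\nu_{j+1}\le1$ for all $j$. These $D_\nu$ are the simple $\SH_n$-modules. The characters $L_\nu$ are known in terms of affine Kazhdan--Lusztig polynomials ([VV]).

\begin{lem}\label{weights}
If $\al$ is restricted, the rank of $z_\ga$ on $D_\al$ is $\langle L_\al,h_\ga\rangle$.
\end{lem}
\begin{proof}
Let $p:\SH_n\to z_\ga\SH_n$ be multiplication by $z_\ga$, and let $\iota$ be the inclusion of $z_\ga\SH_n$ in $\SH_n$. Every homomorphism $\SH_n\to z_\ga\SH_n$ factors through $p$. Every homomorphism in the other direction factors through $\iota$, because $\SH_n$ is self-injective. The simple module $L(\al)$ is generated by $D_\al$, and also by any non-zero vector. Hence $p:D_\al\to L(\al)_\ga$ is surjective and $\iota:L(\al)_\ga\to D_\al$ is injective. Their composite is $z_\ga$.
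\end{proof}

\para
A \emph{triple of size $N$} is a triple of partitions $(\al,\be,\mu)$ with $\al,\be$ restricted and $|\al|+|\be|+2|\mu|=N$. We attach to it the pair $(\la,\tau)$ given by
\begin{equation}\label{rule}
\la=\al+\be+2\mu,\qquad
\tau_j\tau_{j+1}=(-1)^{\al_j-\al_{j+1}+(N-j)(\la_j-\la_{j+1})}\quad(j\ge1),
\end{equation}
with $\tau_j=1$ for large $j$. This is a bijection onto the set of pairs in \ref{orbits}. Indeed, given a pair, the second equation determines $\al_j-\al_{j+1}\in\{0,1\}$. The first then determines $\be_j-\be_{j+1}\in\{0,1\}$ by parity, and finally $\mu_j-\mu_{j+1}$. The last number is $\ge0$, because $\tau_j=\tau_{j+1}$ when $\la_j=\la_{j+1}$.

\para
Let $E$ be $\fp$ or $\fg$, with the trace form. On complexes whose cohomology is locally constant along the $\C^*$-orbits (monodromic complexes) we have the Fourier transform $\Four$, with stalks
\begin{equation}\label{FS}
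(\Four\SF)_y=R\Gamma_c(\{x\mid\operatorname{Re}\tr(xy)\le0\},\SF)[\dim E].
\end{equation}
It preserves perversity and equivariance, commutes with external products, and is an involution on isomorphism classes. It corresponds to the Fourier transform of $\mathscr D$-modules, and it preserves characteristic cycles in $E\times E$ up to the exchange of factors. See [Br], [HK], [KaS]. An equivariant monodromic complex is called \emph{antiorbital} if its Fourier transform is supported on nilpotent elements.

Let $\fc_n$ be the space of monic polynomials of degree $n$. The \emph{type} of a polynomial is the list of multiplicities of its roots. Let $\pi(y)$ be the characteristic polynomial of $y\in E$. We call $y$ \emph{regular} if it has one Jordan block for each eigenvalue, and its type is then the type of $\pi(y)$. The map $\pi$ is smooth on the regular locus $E\reg$. The regular semisimple locus is denoted by $E\rs$.

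\para\label{springer}
We recall Springer theory for $\fg$. Let $\SB$ be the flag variety, $\tilde\fg=\{(x,F)\in\fg\times\SB\mid xF_i\subset F_i\}$, and $\SB_x$ the fibre over $x$. Let $\SG$ be the direct image on $\fg$ of the constant sheaf of $\tilde\fg$, with its $S_N$-action. Let $\SSp$ be its restriction to the nilpotent cone. Write $\SG_\nu,\SSp_\nu$ for the multiplicity complexes of the irreducible representation $\rho_\nu$, where $\rho_{(N)}$ is trivial.

(a) For $x$ nilpotent of type $\ka$, the map $H^*(\SB)\to H^*(\SB_x)$ is surjective and equivariant, where $S_N$ permutes the tautological Chern classes. Moreover $\sum_j[H^{2j}(\SB_x):\rho_\nu]\,t^j=t^{n(\ka)}K_{\nu\ka}(t^{-1})$ ([HS], [L]).

(b) The bundle $\tilde\fg$ and its nilpotent part are orthogonal complements in $\fg\times\SB$. This gives $\Four\SSp\simeq\SG[N]$, and the two actions of $S_N$ differ by the sign character ([HK], [Br]). In particular $\SG_{\nu^t}[N^2]$ is the Fourier transform of the intersection cohomology complex $I_\nu$ of the nilpotent $GL_N$-orbit of type $\nu$.

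(c) Over $\fg\reg$, the variety $\tilde\fg$ is $\fg\reg\times_{\fc_N}\C^N$. So at a regular element of type $\ga$ the stalk of $\SG_{\nu^t}$ lies in degree $0$, and has dimension $\dim\rho_{\nu^t}^{S_\ga}=\langle s_\nu,e_\ga\rangle$.

\section{Intersection cohomology on the space of polynomials}

\para
A representation of $B_n$ is a local system on the set of polynomials in $\fc_n$ with distinct roots. For $\al$ restricted of size $n$, let $\SP_\al$ be the simple perverse sheaf on $\fc_n$ extending $D_\al[n]$. We compute the Euler characteristics of its stalks. The next lemma is a form of the relation between intermediate extensions and braided symmetrizers found in [BFS] and [KS].

\begin{lem}\label{real}
Let $\ga$ be a composition of $n$ and $D$ a finite-dimensional representation of $\prod B_{\ga_i}$. Let $\SP$ be the intermediate extension of $D[n]$ to $\fc_\ga=\prod\fc_{\ga_i}$, and let $\fc_\ga^{\R}$ be the closed subset where all roots are real. Then $\chi_c(\fc^\R_\ga,\SP)$ is the rank of $z_\ga$ on $D$.
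\end{lem}
\begin{proof}
We take $\ga=(n)$; in general one replaces $S_n$ by $S_\ga$ throughout. Let $j:\Omega\to\C^n$ be the complement of the diagonals, and $\SL$ the pull-back of $D$ to $\Omega$. Then $\SP$ is the $S_n$-invariant part of the direct image of $j_{!*}\SL[n]$. For a perverse sheaf $\SF$ on $\C^n$, constructible for the stratification by diagonals, put $\Theta(\SF)=R\Gamma_c(\R^n,\SF)$. We have to compute $\Theta(j_{!*}\SL[n])^{S_n}$.

Let $q:\C^n\to\R^n$ be the imaginary part, and $\iota:\R^n\to\C^n$ multiplication by $\sqrt{-1}$. The strata are stable under separate positive dilations of the real and imaginary parts. Two applications of the contraction principle [KaS, 3.7.5] give
\begin{equation}\label{contr}
\Theta(\SF)=(q_!\SF)_0\simeq R\Gamma(\R^n,q_!\SF)\simeq R\Gamma(\R^n,\iota^!\SF).
\end{equation}
A $d$-dimensional face of the real arrangement lies in a stratum of complex dimension $d$. Hence $\Theta(\SF)$ lies in degrees $\le0$. The same bound holds for $R\Gamma_c(\R^n,\iota^*\mathbb D\SF)$, which is dual to the last term of \eqref{contr}. So $\Theta$ takes values in degree $0$ and is exact. It follows that $\Theta(j_{!*}\SL[n])$ is the image of the map $\Theta(j_!\SL[n])\to\Theta(j_*\SL[n])$.

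For a chamber $C\subset\R^n$, the sets $C+\iota\R^n$ and $\R^n+\iota C$ are convex subsets of $\Omega$. Let $\mathrm{or}$ be the orientation line of $\R^n$. From the definition of $\Theta$, and from \eqref{contr} with base change, we get
\[
\Theta(j_!\SL[n])=\bigoplus_C\Gamma(C+\iota\R^n,\SL)\otimes\mathrm{or},\qquad
\Theta(j_*\SL[n])=\bigoplus_{C'}\Gamma(\R^n+\iota C',\SL)\otimes\mathrm{or}.
\]
The map between them sends a global section of $q_!j_!\SL[n]$ to its stalks at points $v\in C'$. The summand $C$ comes from the extension by zero of $\SL|_{C+\iota\R^n}$, whose image under $q_!$ is constant. So the $(C,C')$-entry is induced by $H^n_c(C+\iota v,\SL)\to H_c^n(\R^n+\iota v,\SL)$. In other words, it is continuation of sections through $C+\iota C'$.

The group $S_n$ permutes the chambers simply transitively and acts on $\mathrm{or}$ by the sign. Thus both spaces of invariants are copies of $D$, and the map between them is $\sum_w\sgn(w)t_w$. Here $t_w$ is transport in $\fc_n$, from the polynomials whose roots have distinct real parts to those whose roots have distinct imaginary parts, through the image of $wC+\iota C'$, for fixed $C,C'$. Take $C'=\pm C$. The loop $t_1^{-1}t_w$ sorts $n$ points lying at distinct heights by a horizontal motion. Each pair crosses at most once and all crossings have the same sign, which is positive for one choice of $\pm$. So these loops run through the braids $\sigma_w$, with matching signs $\sgn(w)$. The map is therefore $t_1z_{(n)}$.
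\end{proof}

\begin{prop}\label{stalkP}
If $f\in\fc_n$ has type $\ka$, then $\chi(\SP_{\al,f})=(-1)^n\langle L_\al,e_\ka\rangle$.
\end{prop}
\begin{proof}
Near $f$, the sheaf $\SP_\al$ is isomorphic to the intermediate extension $\SP$ of $D_\al[n]$ on $\fc_\ka$ near the origin. Dilation of roots shows that $\chi(\SP_0)=\chi_c(\fc_\ka,\SP)$, since all other $\C^*$-orbits have Euler characteristic $0$.

Map $\fc_\ka$ to $\prod\operatorname{Sym}^{\ka_i}\R$ by taking the imaginary parts of the roots. The target is a union of open cells of dimension $\ell(\ga)$, where $\ga$ runs over the concatenations of compositions of the $\ka_i$. The fibre over a point of the cell $\ga$ is $\fc_\ga^\R$. Near this fibre, $\SP$ is the intermediate extension attached to the restriction of $D_\al$ to $\prod B_{\ga_j}$. By Lemmas \ref{real} and \ref{weights},
\[
\chi_c(\fc_\ka,\SP)=\sum_\ga(-1)^{\ell(\ga)}\langle L_\al,h_\ga\rangle .
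\]
Now apply \eqref{eh} to each $\ka_i$.
\end{proof}

\section{Antiorbital complexes}

\para\label{constr}
Let $\al,\be$ be restricted, of sizes $a,b$ with $a+b=N$. Put
\[
\tilde\fp=\{(y,f_1,f_2)\in\fp\reg\times\fc_a\times\fc_b\mid f_1f_2=\pi(y)\}.
\]
The projection $s:\tilde\fp\to\fp\reg$ is finite, and the projection $r:\tilde\fp\to\fc_a\times\fc_b$ is smooth. The spaces $W=V/\operatorname{Ker}f_2(y)$ form a bundle of rank $a$ on $\tilde\fp$, with the non-degenerate form $(f_2(y)v,v')$. The two unit vectors in $\bigwedge^aW$ span a $K$-equivariant local system $\SE$ of rank one. An element $g\in Z_K(y)$ acts on its stalk by $\det(g|W)$.

Let $\SL_{\al,\be}$ be the local system $s_*(\SE\otimes r^*(D_\al\boxtimes D_\be))$ on $\fp\rs$. Its stalk at $y$ is a sum indexed by the sets of $a$ eigenvalues. The group $Z_K(y)=\{\pm1\}^N$ acts on the summands by distinct characters, and monodromy permutes them transitively. The stabilizer of a summand maps onto $B_a\times B_b$. So $\SL_{\al,\be}$ is a simple equivariant local system. Let $\SA_{\al,\be}$ be its intermediate extension to $\fp$. Since $s$ is finite and $r$ is smooth,
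\begin{equation}\label{Areg}
\SA_{\al,\be}|_{\fp\reg}=s_*(\SE\otimes r^*(\SP_\al\boxtimes\SP_\be))[\dim\fp-N].
\end{equation}

The next statement is due to [CVX1], [GVX], where it is expressed through a splitting of the equivariant fundamental group. We give a direct proof in our normalization.

\begin{prop}\label{anti}
$\SA_{\al,\be}$ is antiorbital.
\end{prop}
\begin{proof}
Let $\SV$ be the regular connection on $\fp\rs$ with horizontal sections $\SL_{\al,\be}$. Put $p_k(y)=\tr y^k$, and let $\partial(p_k)$ be the corresponding operator with constant coefficients. The sections of $\SV$ on which all $\partial(p_k)$, $k\ge1$, act nilpotently form a $K$-stable $\mathscr D_\fp$-submodule of $\Gamma(\fp\rs,\SV)$. If it is non-zero, it contains the minimal extension of $\SV$, whose Fourier transform is then supported on $\SN$. So it suffices to find one such section.

Consider $M=\Gamma(\fp\rs,\SV\otimes\bigwedge^aV)^K$. Let $\fa\rs$ be the set of matrices $\operatorname{diag}(y_1,\dots,y_N)$ with distinct entries. Let $\omega$ be the exterior product of the first $a$ basis vectors, and $R=\prod_{i\le a<j}(y_i-y_j)$. Since $\fp\rs=K\times^{N_K(\fa\rs)}\fa\rs$, an element $u\in M$ is determined by the coefficient $u_\omega$ of $\omega$ on $\fa\rs$. This coefficient lies in the summand of $\SV$ indexed by $y_1,\dots,y_a$. On that summand, $\xi=R^{-1/2}\omega$ is a local horizontal section of $\SE$. Writing $u_\omega=R^{-1/2}\xi\otimes\phi$, we obtain an isomorphism
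\[
M\simeq\Gamma(\fa\rs,\SV_\al\boxtimes\SV_\be)^{S_a\times S_b},\qquad u\mapsto\phi,
\]
where $\SV_\al,\SV_\be$ are the regular connections attached to $D_\al,D_\be$, pulled back to ordered roots.

The radial part of $\Delta=\partial(p_2)$ on equivariant sections is
\[
\sum_i\partial_i^2+\sum_{i<j}\frac{\partial_i-\partial_j}{y_i-y_j}+\frac12\sum_{i<j}\frac{X_{ij}^2}{(y_i-y_j)^2},
\]
where $X_{ij}=E_{ij}-E_{ji}$ acts on $\bigwedge^aV$. We have $X_{ij}^2\omega=-\omega$ if $i\le a<j$, and $X_{ij}^2\omega=0$ otherwise. Conjugation by $\prod_{i<j}(y_i-y_j)^{1/2}$ turns the first two sums into $\sum\partial_i^2+\frac12\sum_{i<j}(y_i-y_j)^{-2}$. Hence all terms with $i\le a<j$ cancel. Undoing the conjugation within each of the two groups of variables, we see that $\Delta$ acts on $\phi$ as $\sum_iT_i^2$. Here
\[
T_i=\partial_i+\frac12\sum_j\frac{1-s_{ij}}{y_i-y_j}
\]
are the Dunkl operators of $S_a\times S_b$, the sum being over the $j\ne i$ in the same group as $i$. The $T_i$ commute, and $[\sum T_i^2,y_j]=2T_j$. Therefore the identity $(\ad\Delta)^k(p_k)=2^kk!\,\partial(p_k)$ shows that $\partial(p_k)$ acts on $\phi$ as $\sum_iT_i^k$.

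By [GGOR, 5.7 and 5.14], every finite-dimensional $\SH_a$-module is the monodromy of a module in the category $\mathcal O$ for these Dunkl operators, and the localization of that module is a regular connection. So $\SV_\al$ is generated by a $\C[y_1,\dots,y_a]\rtimes S_a$-module of sections on which the $T_i$ act locally nilpotently. This module contains a non-zero $S_a$-invariant section $\phi'$: multiply any invariant section by a power of the discriminant. Choose $\phi''$ in the same way for $\be$. The components of the element $u$ corresponding to $\phi'\boxtimes\phi''$ are sections of the required kind.
\end{proof}

\para
Now let $(\al,\be,\mu)$ be any triple of size $N$, and put $m=|\mu|$. Let $Z$ be the variety of pairs $(y,U)$, where $y\in\fp$ and $U$ is a $y$-stable isotropic subspace of dimension $m$. It is a vector bundle over the isotropic Grassmannian, of total dimension $\dim\fp-m$. Let $\varpi:Z\to\fp$ be the projection. An equivariant perverse sheaf $\SF$ on $\mathfrak{gl}_m\times\fp(\C^{N-2m})$ pulls back, through $(y|_U,y|_{U^\perp/U})$ and with a shift, to a perverse sheaf $\tilde\SF$ on $Z$. Put $\Ind\SF=\varpi_*\tilde\SF$. This functor commutes with $\Four$ ([H], [CVX1]), and it preserves nilpotent support. By Proposition \ref{anti} and \ref{springer}(b), the complex
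\[
\SA_{\al,\be,\mu}=\Ind(\SG_{\mu^t}[m^2]\boxtimes\SA_{\al,\be})
\]
is antiorbital. For two sets of variables $X,Y$ we put
\[
\Phi_{\al,\be,\mu}(X,Y)=L_\al(X,-Y)\,L_\be(X,Y)\,s_\mu(X^2,Y^2).
\]
Traces on complexes will always mean alternating sums over the cohomology.

\begin{prop}\label{traceA}
\begin{enumerate}
\item The restriction of $\SA_{\al,\be,\mu}$ to $\fp\reg$ is a simple equivariant perverse sheaf.
\item Let $V=V'\oplus V''$ be an orthogonal decomposition and $\ve=1\oplus(-1)$. Let $y'\in\fp(V')$ and $y''\in\fp(V'')$ be regular, of types $\ga',\ga''$, with no common eigenvalue. Then
\[
\tr(\ve,(\SA_{\al,\be,\mu})_{y'\oplus y''})=(-1)^{\dim\fp}\langle\Phi_{\al,\be,\mu},e_{\ga'}(X)e_{\ga''}(Y)\rangle .
\]
\end{enumerate}
\end{prop}
\begin{proof}
For regular $y$, the $y$-stable subspaces are the $U=\operatorname{Ker}g(y)$ for monic divisors $g$ of $\pi(y)$. Such a $U$ is isotropic exactly when $g^2$ divides $\pi(y)$. Hence $\varpi$ is finite over $\fp\reg$, and birational onto its image. The pull-back $\tilde\SF$ of $\SG_{\mu^t}[m^2]\boxtimes\SA_{\al,\be}$ is simple with support $Z$. This proves (i).

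For (ii), let $y=y'\oplus y''$, and let $\ka=(\ga',\ga'')$ be its type. The elements $y|_U$ and $y|_{U^\perp/U}$ are regular. By \eqref{Areg}, the stalk at $y$ is a direct sum over the factorizations $\pi(y)=f_1f_2g^2$, that is, over the decompositions $\ka=\ga+\delta+2\zeta$ with $|\ga|=|\al|$, $|\delta|=|\be|$, $|\zeta|=m$. The element $\ve$ is a polynomial in $y$, so it preserves every summand. It acts trivially on the stalk of $\SG_{\mu^t}$, because centralizers in $GL_m$ are connected. So it acts only through $\SE$, by $(-1)^{c(\ga)}$, where $c(\ga)$ is the number of roots of $f_1$, with multiplicity, that are eigenvalues of $y''$. By Proposition \ref{stalkP} and \ref{springer}(c), the trace is
\[
(-1)^{\dim\fp-m}\sum_{\ka=\ga+\delta+2\zeta}(-1)^{c(\ga)}\langle L_\al,e_\ga\rangle\langle L_\be,e_\delta\rangle\langle s_\mu,e_\zeta\rangle .
\]
By \eqref{coprod} this is the stated value.
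\end{proof}

\section{Trace functions}

\para
Let $E$ be a complex vector space with a non-degenerate symmetric form $(\,,)$. For a $\C^*$-invariant constructible function $f$ on $E$, put
\[
\hat f(y)=\int_{\operatorname{Re}(x,y)\le0}f(x)\,d\chi_c .
\]
Up to the sign $(-1)^{\dim E}$, this is the effect of $\Four$ on Euler characteristics of stalks. In particular it commutes with external products. Let $g$ be an orthogonal involution of $E$, and $\SF$ a monodromic complex with an isomorphism $g^*\SF\simeq\SF$. We write $\SF^g$ for the function $x\mapsto\tr(g,\SF_x)$ on the fixed space $E^g$.

\begin{lem}\label{lef}
We have $(\Four\SF)^g=(-1)^{\dim E}\widehat{\SF^g}$, where the transform on the right is taken in $E^g$.
\end{lem}
\begin{proof}
For $y\in E^g$, the half-space in \eqref{FS} is $g$-stable. Triangulate its one-point compactification equivariantly and compatibly with $\SF$, so that every $g$-stable simplex is fixed pointwise. Only the fixed open simplices contribute to the trace of $g$ on $R\Gamma_c$. Their total contribution is $\widehat{\SF^g}(y)$.
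\end{proof}

\begin{prop}\label{HL}
Let $1_\ka$ be the characteristic function of $\SO_\ka\subset\fp$. If $y\in\fp$ is regular of type $\ga$, then
\[
\hat1_\ka(y)=(-1)^{d(\ka)}\langle P_\ka,e_\ga\rangle .
\]
\end{prop}
\begin{proof}
We apply Lemma \ref{lef} to $E=\fg$ and $g(x)=x^*$, so that $E^g=\fp$. The involution $(x,F)\mapsto(x^*,F^\perp)$ of $\tilde\fg$ gives isomorphisms $\phi:g^*\SG\simeq\SG$ and $\phi:g^*\SSp\simeq\SSp$. They are compatible with the isomorphism in \ref{springer}(b).

This involution reverses the order of the eigenvalues. So conjugation by $\phi$ acts on $S_N$ as conjugation by the longest element $w_0$, and $\phi'=w_0\phi$ commutes with $S_N$. We use $\phi'$ to define trace functions for $\SG_\nu$ and $\SSp_\nu$. The sign twist in \ref{springer}(b) and Lemma \ref{lef} give
\begin{equation}\label{twist}
\widehat{\SSp_\nu^{\,g}}=\sgn(w_0)\,\SG_{\nu^t}^{\,g},\qquad\sgn(w_0)=(-1)^{\binom N2}.
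\end{equation}

At a regular $y\in\fp$, the map $\phi'$ fixes every ordering of the eigenvalues. So $\SG^{\,g}_{\nu^t}(y)=\langle s_\nu,e_\ga\rangle$ by \ref{springer}(c). On $H^2(\SB)$, the map $\phi$ sends the $i$-th tautological class to the negative of the $(N+1-i)$-th. Hence $\phi'=(-1)^j$ on $H^{2j}(\SB)$. By \ref{springer}(a), the same holds on $H^{2j}(\SB_x)$ for $x\in\SN$, and
\[
\SSp_\nu^{\,g}=\sum_\ka(-1)^{n(\ka)}K_{\nu\ka}(-1)\,1_\ka .
\]
Now \eqref{twist} reads $\sum_\ka K_{\nu\ka}(-1)(-1)^{d(\ka)}\hat1_\ka(y)=\langle s_\nu,e_\ga\rangle$. The proposition follows on inverting the unitriangular matrix $(K_{\nu\ka}(-1))$.
\end{proof}

\section{Determination of the correspondence}

Let $\ka',\ka''$ be partitions with $|\ka'|+|\ka''|=N$. Choose an orthogonal decomposition $V=V'\oplus V''$ and nilpotent elements $x'\in\fp(V')$, $x''\in\fp(V'')$ of types $\ka',\ka''$. Put $\ve=1\oplus(-1)$. For a $K$-equivariant complex $M$ on $\SN$, write
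\[
M(\ka',\ka'')=\tr(\ve,M_{x'\oplus x''}).
\]
Every element of every group $A(x)$ is represented by such an $\ve$.

\begin{thm}\label{main}
Let $(\la,\tau)$ correspond to $(\al,\be,\mu)$ under \eqref{rule}, and put $M=\IC(\la,\tau)$.
\begin{enumerate}
\item $\Four M\simeq\SA_{\al,\be,\mu}$.
\item The traces on the stalks of $M$ are given by
\begin{equation}\label{green}
\begin{split}
&L_\al(X,-Y)L_\be(X,Y)s_\mu(X^2,Y^2)\\
&\qquad=\sum_{\ka',\ka''}(-1)^{d(\ka')+d(\ka'')}M(\ka',\ka'')\,P_{\ka'}(X)P_{\ka''}(Y).
\end{split}
\end{equation}
\item The multiplicity of $\overline{T^*_{\SO_\ka}\fp}$ in the characteristic cycle of $M$ is the coefficient of $m_\ka$ in $L_\al(X)L_\be(X)s_\mu(X^2)$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix a triple, and put $\Phi=\Phi_{\al,\be,\mu}$. By Proposition \ref{traceA}(i), exactly one composition factor $\SA$ of the perverse cohomology of $\SA_{\al,\be,\mu}$ is non-zero on $\fp\reg$, and it agrees with $\SA_{\al,\be,\mu}$ there. It is antiorbital, so $\SA=\Four M'$ with $M'=\IC(\la',\tau')$ for some pair $(\la',\tau')$.

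We first prove \eqref{green} for $M'$. Fix $V=V'\oplus V''$. The fixed space of $\ve$ in $\fp$ is $\fp(V')\times\fp(V'')$, and on it
\[
(M')^\ve=\sum M'(\ka',\ka'')\,1_{\ka'}\boxtimes1_{\ka''}.
\]
Take $y',y''$ as in Proposition \ref{traceA}(ii); all types $\ga',\ga''$ occur. By Lemma \ref{lef} and Proposition \ref{HL},
\[
(-1)^{\dim\fp}\tr(\ve,\SA_{y'\oplus y''})=\sum(-1)^{d(\ka')+d(\ka'')}M'(\ka',\ka'')\langle P_{\ka'},e_{\ga'}\rangle\langle P_{\ka''},e_{\ga''}\rangle .
\]
By Proposition \ref{traceA}(ii), the left side equals $\langle\Phi,e_{\ga'}(X)e_{\ga''}(Y)\rangle$. The $e_\ga$ form a basis, so \eqref{green} holds for $M'$.

Put $Y=0$. The left side of \eqref{green} becomes $m_{\al+\be+2\mu}+{}$lower terms, and the right side becomes $m_{\la'}+{}$lower terms. Hence $\la'=\la$.

Next fix $i$ with $\la_i>0$, and let $\ka$ be $\la$ with the part $\la_i$ removed. We compare the coefficients of $m_\ka(X)m_{(\la_i)}(Y)$. The only way to write $\la$ as a sum of weights of $L_\al$, $L_\be$ and $s_\mu(X^2)$ is $\al+\be+2\mu$. So the coefficient on the left is $(-1)^{\al_i}$. A term on the right can contribute only if $\ka''=(\la_i)$, $\ka'\ge\ka$ and $\ka'\cup\ka''\le\la$, which forces $\ka'=\ka$. Since $M'(\ka,(\la_i))=(-1)^{d(\la)}\tau'_i$, we obtain
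\[
\tau_i'=(-1)^{\al_i+d(\la)-d(\ka)-d((\la_i))}.
\]
Moreover
\[
d(\la)-d(\ka)-d((\la_i))=\la_i(N-\la_i)-\sum_{j\ne i}\min(\la_i,\la_j)\equiv(N-i)\la_i+\sum_{j>i}\la_j\pmod2 .
\]
The resulting formula for $\tau'_i$ is also valid when $\la_i=0$. Multiplying the formulas for $i$ and $i+1$ gives \eqref{rule}. Thus $M'=M$, and (ii) is proved.

As \eqref{rule} is a bijection, every simple antiorbital perverse sheaf is one of the sheaves $\SA$ above. In particular, it is non-zero on $\fp\reg$. So $\SA_{\al,\be,\mu}$ has no composition factor other than $\SA$, which proves (i).

It remains to prove (iii). Let $E$ be $\fp$ or $\fg$, and let $E_\ka$ be the set of regular elements of type $\ka$. A conormal vector to $E_\ka$ at $y$ commutes with $y$ and is orthogonal to the spectral projections of $y$. By a dimension count, the conormal space consists of all nilpotent polynomials in $y$. A generic one has Jordan type $\ka$. Hence, after the exchange of factors, the conormal variety of $E_\ka$ is that of the nilpotent orbit of type $\ka$. So we must find its multiplicity in the characteristic cycle of $\Four M$.

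Let $F$ be a symmetric function of degree $N$. Let $\varphi_F$ be the function on $\fc_N$ with value $\langle F,e_\ga\rangle$ on polynomials of type $\ga$. Consider the multiplicity along $E_\ka$ in the characteristic cycle of the function $(-1)^{\dim E}\pi^*\varphi_F$ on $E\reg$. It is linear in $F$. It is the same for $\fp$ and for $\fg$, since $\pi$ is smooth on $E\reg$. For $E=\fg$ and $F=s_\nu$, this function is the stalk Euler characteristic of $\Four I_\nu$, by \ref{springer}. The multiplicity is then the Kostka number $\langle s_\nu,h_\ka\rangle$, by [EM]. So it is $\langle F,h_\ka\rangle$ for all $F$. By (i) and Proposition \ref{traceA}(ii), the sheaf $\Four M$ corresponds to $F=\Phi(X,0)$. This proves (iii).
\end{proof}

By the odd vanishing theorem of [LY, \S14], the stalks of $M$ lie in degrees congruent to $d(\la)$ modulo $2$. Thus \eqref{green} determines the total stalk $\bigoplus_i\mathcal H^i_x(M)$ as a representation of $A(x)$, for every $x\in\SN$.

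\begin{cor}\label{cor}
With the same notation, $\IC(\la,\tau)\simeq\Ind(I_\mu\boxtimes\IC(\al+\be,\tau))$. The sheaf $\Four\IC(\la,\tau)$ has full support if and only if $\mu=\emptyset$. In that case its generic rank is $\binom N{|\al|}\dim D_\al\dim D_\be$.
\end{cor}
\begin{proof}
The triple $(\al,\be,\emptyset)$ gives the same signs $\tau$ in \eqref{rule}. The first claim follows from Theorem \ref{main}(i), since $\Ind$ commutes with $\Four$. The others follow from the construction of $\SA_{\al,\be,\mu}$.
\end{proof}

By \eqref{rule}, $\mu=\emptyset$ means that $\la_j-\la_{j+1}\le2$ for all $j$, with $\tau_j\ne\tau_{j+1}$ in the case of equality. This is the cuspidality condition of [SY, 9.6]. So the first claim of the corollary is the $O_N$-equivariant form of the correspondence in [SY, 9.9 and 10.6]. The rest of Theorem \ref{main} describes the cuspidal objects from which that correspondence starts.

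\para\label{SO}
We pass to $H=SO(V)$. Tensoring with $\det$ multiplies $\tau_i$ by $(-1)^{\la_i}$, and so exchanges $\al$ and $\be$. If $\la$ has an odd part, then $\al\ne\be$, the sheaf $\IC(\la,\tau)$ remains simple for $H$, and its label is $(\{\al,\be\},\mu)$. If all parts of $\la$ are even, then $\al=\be$ and $\SO_\la$ is a union of two $H$-orbits. In this case $\IC(\la,\tau)$ and $\SA_{\al,\al,\mu}$ each split into two summands, which are exchanged by $K/H$. We name the summands of $\SA_{\al,\al,\mu}$ after the orbits from which they come.

To compare with [CVX1], split the equivariant fundamental group by the Kostant section. This section sends $f\in\fc_N$ to multiplication by $z$ on $\C[z]/(f)$, with the form $\operatorname{Res}(uv/f)$. Along it, $W$ is $\C[z]/(f_1)$ with the form $\operatorname{Res}(uv/f_1)$. This form has constant discriminant, so $\SE$ is trivial there. Thus $\SL_{\al,\be}$ is induced from $D_\al\boxtimes D_\be$. With simple Hecke modules labelled by partitions into distinct parts, the complex $\SA_{\al,\be,\mu}$ is, on traceless matrices, the one attached in [CVX1] to $(\mu^t;\al^t,\be^t)$.

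For example, let $N$ be odd and $\la=(2^i1^{N-2i})$ with $i\ge1$. For the constant local system, \eqref{rule} gives $\{\al,\be\}=\{(1^i),(1^{N-i})\}$, so the transform has rank $\binom Ni$ and finite monodromy. For the other $H$-equivariant local system it gives $\{\al,\be\}=\{\la,\emptyset\}$. This agrees with [CVX2].

\section{Positive characteristic}

Let $\mathbf k$ be an algebraically closed field of characteristic $p>2$, and use $\bar{\mathbf Q}_l$-coefficients with $l\ne p$. The facts in \ref{orbits} hold over $\mathbf k$, by [SY, \S7].

\begin{prop}
The stalks of $\IC(\la,\tau)$, with the action of the component groups, are the same over $\mathbf k$ as over $\C$. In particular, \eqref{green} holds over $\mathbf k$.
\end{prop}
\begin{proof}
We may take $\mathbf k=\bar{\mathbf F}_p$. Let $R$ be its ring of Witt vectors, and identify an algebraic closure of the fraction field of $R$ with $\C$. Let $\Psi$ be the nearby cycles functor for $\fp$ over $R$, and let $M=\IC(\la,\tau)$ on the geometric generic fibre. Then $\Psi M$ is an equivariant perverse sheaf on the nilpotent variety over $\mathbf k$.

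Fix $\ka$. A normal Jordan basis ([SY, 7.2]) defines over $R$ an element $x$ of type $\ka$, the elements $\ve_i$, and a cocharacter $h$ of $K$ commuting with them such that $\operatorname{Ad}h(t)x=t^2x$. The map $\ad x:\operatorname{Lie}K\to\fp$ has the same rank on both fibres ([SY, 7.4]). So its image has a free complement $\mathfrak s$, stable under $h$ and the $\ve_i$. By $\mathfrak{sl}_2$-theory on the generic fibre, the weights of $h$ on $\mathfrak s$ are $\le0$. Hence the action $t^2\operatorname{Ad}h(t)^{-1}$ contracts $S=x+\mathfrak s$ to $x$. The map $K\times S\to\fp$ is smooth at $(1,x)$, and therefore everywhere. It follows that $(\Psi M)|_S=\Psi(M|_S)$.

Nearby cycles commute with hyperbolic localization of monodromic complexes ([R, Theorem 3.3]). For the contracting action on $S$ and its inverse, this says that $\Psi$ commutes with taking the stalk and the costalk at $x$. These isomorphisms are compatible with the $\ve_i$. So $\Psi M$ has the same stalks and costalks as $M$ along every orbit. The orbits have the same dimensions on both fibres. Hence $\Psi M$ satisfies the conditions that characterize $\IC(\la,\tau)$ over $\mathbf k$.
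\end{proof}

\section*{Appendix}

The table lists the pairs for $N=4$, up to tensoring with $\det$. One sign is given for each distinct part of $\la$. We have $L_{21^2}=s_{21^2}-s_{1^4}$, and $L_\al=s_\al$ for the other restricted partitions that occur. The absolute value of the coefficient of $P_\ka$ is the total dimension of the stalk on $\SO_\ka$.

\begin{center}
\renewcommand\arraystretch{1.15}
\begin{tabular}{|c|ccc|l|}
\hline
$(\la;\tau)$&$\al$&$\be$&$\mu$&$L_\al(X)L_\be(X)s_\mu(X^2)$\\ \hline
$(4;+)$&$\emptyset$&$\emptyset$&$2$&$P_4-2P_{31}+3P_{2^2}-2P_{21^2}+4P_{1^4}$\\
$(4;-)$&$1$&$1$&$1$&$P_4-2P_{21^2}$\\
$(31;++)$&$\emptyset$&$1^2$&$1$&$P_{31}-2P_{2^2}+P_{21^2}-4P_{1^4}$\\
$(31;+-)$&$21$&$1$&$\emptyset$&$P_{31}$\\
$(2^2;+)$&$\emptyset$&$\emptyset$&$1^2$&$P_{2^2}-2P_{21^2}+4P_{1^4}$\\
$(2^2;-)$&$1^2$&$1^2$&$\emptyset$&$P_{2^2}+2P_{1^4}$\\
$(21^2;++)$&$21^2$&$\emptyset$&$\emptyset$&$P_{21^2}-2P_{1^4}$\\
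$(21^2;-+)$&$1^3$&$1$&$\emptyset$&$P_{21^2}$\\
$(1^4;+)$&$\emptyset$&$1^4$&$\emptyset$&$P_{1^4}$\\ \hline
\end{tabular}
\end{center}

\end{document}
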